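# Analytic collapsing cavities and implosions for every adiabatic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the isentropic Euler equations in any dimension $d\ge2$. For every $\gamma>1$ we construct a self-similar collapsing cavity (a "holosphere") that is analytic across the sonic line. There is a threshold $\gamma_c(d)>3$ such that infinitely many exist for every $\gamma<\gamma_c$, with exponents accumulating at a critical value. For $\gamma>\gamma_c$ this accumulation does not occur. The same argument gives infinitely many smooth imploding profiles for every $\gamma>1$. No non-vanishing hypothesis and no numerical computation is used.

## 1. Introduction

Let $d\ge2$, $\gamma>1$ and $\ell=2/(\gamma-1)$. Consider
$$\partial_\tau\rho+\nabla\cdot(\rho\mathbf u)=0,\qquad \partial_\tau\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla\rho^{\gamma-1}=0,\qquad \mathbf X\in\mathbb R^d,\ \tau<0.$$
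For $r>1$, the ansatz
$$\mathbf u=-\frac{\mathbf X}{r|\tau|}\,w(x),\qquad \rho^{1/\ell}=\sqrt{\frac\ell2}\,\frac{|\mathbf X|}{r|\tau|}\,\sigma(x),\qquad e^x=Z=\frac{|\mathbf X|}{|\tau|^{1/r}}$$
gives Guderley's system
$$\Delta w'=-\Delta_1,\qquad \Delta\sigma'=-\Delta_2,\tag{1.1}$$
where
$$\Delta=(1-w)^2-\sigma^2,\qquad \Delta_1=w(w-1)(w-r)-\big(dw-\ell(r-1)\big)\sigma^2,$$
$$\Delta_2=\frac\sigma\ell\left[(\ell+d-1)w^2-(\ell+d+\ell r-r)w+\ell r-\ell\sigma^2\right].$$

A *cavity profile* is a $C^1$ solution on $Z>Z_1>0$, with $\sigma>0$, such that $(w,\sigma)\to P_1=(1,0)$ as $Z\downarrow Z_1$ and $(w,\sigma)\to P_4=(0,0)$ as $Z\to\infty$. We call it *analytic* if $w$ and $\sigma^2$ are real analytic on $[Z_1,\infty)$ and $\partial_Z\sigma^2(Z_1)>0$. The cavity wall is then a material surface satisfying the physical vacuum condition.

An *analytic implosion profile* is a solution tending to $P_4$ for which $w$ and $Z\sigma>0$ are real analytic functions of $Z^2\in[0,\infty)$.

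Set
$$r_+=1+\frac{d-1}{(1+\sqrt\ell)^2},\qquad r^*=\frac{d+\ell}{\ell+\sqrt d}\le r_+.$$
For $1<r\le r_+$, the vector field $V=(\Delta_1,\Delta_2)$ has equilibria $P_j=(1-\sigma_j,\sigma_j)$, $j=2,3$, on the sonic line $w+\sigma=1$, with $\sigma_3\le\sigma_2$. A profile can cross this line only at these points.

### Previous results

Collapsing cavities were studied, with the help of numerical integration, by Hunter [8], Brushlinskii–Kazhdan [3] and Lazarus [13]. Discrete families of analytic solutions and a change of behaviour at large $\gamma$ already appear in that literature. Jenssen and Tsikkou [10] rigorously constructed non-isentropic cavity flows.

The best theorem on smooth isentropic cavities that we know is due to Kim [11]. It gives a sequence $r_n\uparrow r_+$ of cavity profiles that are $C^\infty$ through $P_3$, provided that
$$d-1<\ell<d\qquad\text{and}\qquad S_\infty(d,\ell)\ne0.$$
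Here $S_\infty$ is the sum of a recursively defined series. For $d=2,3$, a numerical evaluation and analyticity in $\ell$ leave an unidentified discrete set of possible exceptions.

Kim's method is that of Merle, Raphaël, Rodnianski and Szeftel [14], who obtained infinitely many smooth implosion profiles for $\ell\neq d$ under conditions of the same kind. For $d=3$, Buckmaster, Cao-Labora and Gómez-Serrano [4] obtained, with computer assistance, one implosion profile for every $\gamma>1$ and infinitely many for $\gamma=7/5$. Shao, Wang, Wei and Zhang [16] obtained infinitely many for $d=3$, $\gamma=5/3$. See [5] for non-isentropic implosions and [6] for instability results.

### New results

**Theorem A (cavities).** For every $d\ge2$ there is $\ell_c=\ell_c(d)\in(0,1)$ with the following properties.

1. For every $\ell>0$ there is an analytic cavity profile with $r\in(1,r_+]$.
2. Let $\ell>\ell_c$. Put $r_c=r_+$ if $\ell\le d$ and $r_c=r^*$ if $\ell\ge d$. There is a sequence $r_n\uparrow r_c$ of exponents with an analytic cavity profile through $P_3$.
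3. If $\ell<\ell_c$, there is no cavity profile for any $r$ in a neighbourhood of $r_+$.

**Theorem B (implosions).** Let $d\ge2$ and $\ell>0$. Put $r_c=r^*$ if $\ell\le d$ and $r_c=r_+$ if $\ell\ge d$. There is a sequence $r_n\uparrow r_c$ of exponents with an analytic implosion profile through $P_2$.

All these profiles satisfy $Z^r(w,\sigma)\to(w_\infty,\sigma_\infty)$ with $\sigma_\infty>0$.

Both sequences come with a count. Let $k(r)\ge1$ be the ratio of the eigenvalues of $V$ at the sonic point, which tends to infinity as $r\uparrow r_c$. In any left neighbourhood of $r_c$,
$$\#\{n:k(r_n)\le K\}\ge\left(\tfrac12-o(1)\right)K\qquad(K\to\infty).\tag{1.2}$$

Theorem A removes the hypothesis $S_\infty\ne0$ from [11] and replaces the interval $(d-1,d)$ by $(\ell_c,\infty)$. This range contains every $\gamma\in(1,3]$, including the degenerate case $\ell=d$. By part 3 it is sharp, except possibly for its endpoint. Theorem B removes all exceptional exponents from the existence theorem of [14]. We make no claim about stability.

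### Method

The proofs in [11, 14] use the divergence of a formal centre manifold, a mechanism explained in [12]. We instead compare, at a complex point, the incoming solution with the separatrix of a nearby saddle.

Their difference is a bounded holomorphic function on a half-plane of parameters. Unless it vanishes identically, the Blaschke condition prevents it from cancelling the rotation produced by a half turn around the sonic node. This gives infinitely many analytic solutions (§5). Identical vanishing is excluded by continuing to a non-physical parameter where the solution is explicit (§4).

Continuation in complex time is a standard device for saddle-node unfoldings; see [15]. A reduction related to that of §2 is used in [16]. Barriers and shooting are used for neighbouring problems in [4, 9].

We use four classical facts.

**(F1) Briot–Bouquet.** Suppose $\mathcal F$ is holomorphic, $\mathcal F(0,\phi_*)=0$ and $\partial_\phi\mathcal F(0,\phi_*)\notin\{1,2,\dots\}$. Then $\zeta\phi'=\mathcal F(\zeta,\phi)$ has a unique holomorphic solution with $\phi(0)=\phi_*$. It depends holomorphically on parameters.

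**(F2) Stable manifolds** [7, Ch. 2]. At an equilibrium of an analytic planar field with eigenvalues $\lambda_1<0\le\lambda_2$, there is a unique invariant curve tangent to the $\lambda_1$-direction, and it is analytic. Other orbits can converge to the equilibrium only if $\lambda_2=0$, and they are then tangent to the kernel.

**(F3) Poincaré–Dulac with parameters** [1, 2]. Let an analytic family of planar fields have, at $q=q_0$, an equilibrium with negative real eigenvalues of ratio $k(q_0)\ge1$. There are local coordinates $(z_1,z_2)$, jointly analytic in the point and in $q$, in which the field is linear if $k(q_0)\notin\{2,3,\dots\}$. If $k(q_0)=N\in\{2,3,\dots\}$, there are such coordinates in which it is
$$\lambda(q)\left[z_1\partial_{z_1}+\big(k(q)z_2+\mathcal R(q)z_1^N\big)\partial_{z_2}\right].$$

**(F4) Blaschke.** If a bounded holomorphic function on $\operatorname{Re}\kappa>\kappa_0>0$ is not identically zero, its real zeros $\kappa_j\ge\kappa_0+1$ satisfy $\sum1/\kappa_j<\infty$. In particular, only $o(K)$ of them are at most $K$.

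## 2. One Abel equation for both problems

Put
$$m=d-1,\qquad \epsilon=r-1,\qquad \theta=\frac m\epsilon-\ell-1,\qquad \Pi(v)=mv^2-\big(m-(\ell-1)\epsilon\big)v+\epsilon.$$
The values $r_+$ and $r^*$ correspond to $\theta=2\sqrt\ell$ and $\theta=\sqrt d+\ell/\sqrt d$. Away from $\Delta=0$, solutions of (1.1) are orbits of $(\dot w,\dot\sigma)=V$, reparametrized by $\dot x=-\Delta$. We have
$$\ell\Delta_2=\sigma\big(\Pi(1-w)+\ell\Delta\big).\tag{2.1}$$
On the sonic line $L=\{w+\sigma=1,\ \sigma>0\}$,
$$V=\frac{\sigma\Pi(\sigma)}{\ell}\,(\ell,1),\qquad \Pi(\sigma)=\epsilon\,(w^2+\ell\sigma^2-\theta w\sigma).\tag{2.2}$$
Thus $\sigma_2,\sigma_3$ are the roots of $\Pi$. There is one further equilibrium with $w,\sigma>0$, namely $P_5=\frac{r}{d+\ell}(\ell,\sqrt d)$. It satisfies $w+\sigma=r/r^*$.

In the quadrant $w,\sigma>0$ use the coordinates
$$t=\frac{w^2}{w^2+\ell\sigma^2},\qquad y=\frac{mw}{\epsilon}-\ell-\theta t.$$
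So $t$ labels rays from the origin, and $y$ increases outward on each ray. Direct substitution gives
$$\dot w=\frac{w}{\ell t}\big[\ell t(w-1)(w-r)-(1-t)w(dw-\ell\epsilon)\big],\qquad \frac{\dot\sigma}\sigma-\frac{\dot w}w=\frac{\epsilon w}{\ell t}\,y.$$
After division by the positive factor $\epsilon w/(m\ell t)$, the field becomes
$$\dot t=-2m\,t(1-t)\,y,\qquad \dot y=g-fy+hy^2,\tag{2.3}$$
where, with $(\alpha,\beta)=(\ell,d)$ and $\Lambda=d\alpha/\beta$,
$$g=\big(\beta t-\alpha(1-t)\big)\big(\Lambda-\theta^2t(1-t)\big),$$
$$f=\alpha(d+1)+2(\ell+1)\theta\,t(1-t),\qquad h=\alpha t-\beta(1-t).$$
The first factor of $g$ vanishes at $P_5$. The second vanishes at $P_2$ and $P_3$, and $t(P_2)\le\frac12\le t(P_3)$. By (2.2),
$$\operatorname{sign}y=\operatorname{sign}\big[(w-\ell\sigma)\,\Pi(\sigma)\big]\quad\text{on }L\cap\{w>0\}.\tag{2.4}$$

We treat two cases together.

- **Case C (cavity):** $(\tilde t,\tilde y,\tilde\theta)=(t,y,\theta)$ and $(\alpha,\beta,\Lambda)=(\ell,d,\ell)$.
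- **Case I (implosion):** $(\tilde t,\tilde y,\tilde\theta)=(1-t,\,-\tfrac d\ell y,\,\tfrac d\ell\theta)$ and $(\alpha,\beta,\Lambda)=(d,\ell,d^2/\ell)$.

In both cases the new variables satisfy (2.3) with the stated $\alpha,\beta,\Lambda$, up to a positive constant factor. Finally put
$$\tilde\theta=q+\frac\Lambda q,\qquad a=\frac{q^2}\Lambda,\qquad \tilde t=\frac1{1+as},\qquad \tilde y=\tilde t\,\eta.$$
After division by $\alpha\tilde t^{\,2}$ we obtain $\dot s=A\eta$ and $\dot\eta=G-F\eta+H\eta^2$. Equivalently,
$$\mathcal N[\eta]:=G-F\eta+H\eta^2-A\eta\,\eta'=0,\tag{2.5}$$
with
$$A=\frac{2m}\alpha s(1+as),\qquad G=(1-s)(1-a^2s)(d-q^2s),$$
$$F=(d+1)(1+as)^2+\frac{2(\ell+1)}\alpha q(1+a)s,\qquad H=1+\frac{2m-\beta}\alpha as.$$
This equation is polynomial in $q$, so it also makes sense for $q\le0$.

Let $q_c=\min(\sqrt d,\sqrt\Lambda)$. As $q$ increases from $0$ to $q_c$, the exponent $r$ increases from $1$ to the value $r_c$ of the corresponding theorem. In this range $(s,\eta)=(1,0)$ is $P_3$ in Case C and $P_2$ in Case I. The other sonic equilibrium is at $s=a^{-2}$, and $P_5$ is at $s=d/q^2$.

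The eigenlines at $(1,0)$ are $\eta=\mu(1-s)$, with eigenvalue $-A(1)\mu$, where $\mu$ is a root of
$$\chi(\mu)=\frac{2m}\alpha\mu^2-F_0\,\mu+(d-q^2)(1-a),\qquad F_0=(d+1)(1+a)+\frac{2(\ell+1)}\alpha q.$$
When the roots are real we call them $\mu_-\le\mu_+$. If they are positive, $k=\mu_+/\mu_-$ satisfies
$$k+2+\frac1k=\Phi(q):=\frac{\alpha F_0^2}{2m(d-q^2)(1-a)}=\frac{F(1)^2}{A(1)\,|G'(1)|}.\tag{2.6}$$
Clearly $\Phi'>0$ on $[0,q_c)$.

### The incoming solution

By (F1), with exponent $-\alpha/2$, equation (2.5) has a unique analytic solution $\eta_1(s;q)$ with $\eta_1(0;q)=1$. We continue it to the right while it is positive. The equation
$$A\,(\eta^2)'=2(G-F\eta+H\eta^2)$$
shows that $\eta_1$ cannot blow up and cannot reach zero where $G>0$.

Hence, for $|q|\le q_c$, the function $\eta_1$ is positive on $[0,1)$, is jointly analytic in $(s,q)$ there, and has a limit $\eta_1(1^-)\ge0$. We say that it *overshoots* if this limit is positive. Overshooting is an open condition on the parameters.

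Call $q\in(-q_c,q_c)$ **regular** if $\eta_1(\cdot\,;q)$ extends analytically to $s=1$ and vanishes there. In that case $-\eta_1'(1)$ is a real root of $\chi$.

## 3. A barrier

**Lemma 1.** Suppose $1\le\mu\le d$, $(\mu-q^2)(d\mu-q^2)\ge0$ and $\chi(\mu)<0$. Then $\eta_1\le\mu(1-s)$ for $s<1$, as long as $\eta_1$ remains positive.

*Proof.* For $\bar\eta=\mu(1-s)$ we have $\mathcal N[\bar\eta]=(1-s)B(s)$, where
$$B=(1-a^2s)(d-q^2s)-\mu F+\mu^2\big[(1-s)H+A\big].$$
This is a quadratic polynomial in $s$, with
$$B(0)=(\mu-1)(\mu-d),\qquad B(1)=(1+a)\chi(\mu),\qquad \tfrac12B''=\frac a\Lambda(\mu-q^2)(d\mu-q^2).\tag{3.1}$$
By convexity, $B\le0$ on $[0,1]$. Therefore $v=\bar\eta-\eta_1$ satisfies
$$A\bar\eta\,v'+\big[F-H(\bar\eta+\eta_1)+A\eta_1'\big]v\ge0.$$
If $\mu>1$, then $v(0)>0$, so $v$ stays positive. If $\mu=1$, the integrating factor behaves like $s^{\alpha/2}$ at $0$, and integration from $0$ gives $v\ge0$. ∎

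At $q=q_c$ we have $\mu_-=0$ and $\mu_+=\alpha F_0/(2m)>\alpha(1+a)/2$. By (F2), exactly one of the following holds at $q_c$:

- $\eta_1$ overshoots;
- $\eta_1$ is *strong*, meaning $\eta_1\sim\mu_+(1-s)$;
- $\eta_1$ is *slow*, meaning $\eta_1=o(1-s)$.

**Lemma 2.** At $q=q_c$, the solution $\eta_1$ is slow in Case I for all $\ell>0$, and in Case C for all $\ell\ge1$.

*Proof.* It suffices to apply Lemma 1 with some $\mu<\mu_+$.

In Case C take $\mu=q_c^2\in[1,d]$. Then $\mu_+>(\ell+q_c^2)/2\ge\mu$.

In Case I we have $\mu_+>d(1+a)/2$. If $q_c^2=d$, take $\mu=1$. Otherwise $a=1$ and $q_c^2<d$, and we take $\mu=d$. ∎

## 4. Not every parameter is regular

We first choose the endpoint of a continuation in $q$.

**Lemma 3.** There is $q_1\in[-1,0]$, with $q_1>-q_c$, such that:

(a) either $q_1=-1$, or $\chi$ has no positive root at $q=q_1$;

(b) if $q_1\le q<0$ and $\chi$ has positive roots with $\mu_+\ge2\mu_-$, then $\mu_+>1$ and $\mu_-<d$.

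*Proof.* For $|q|<q_c$, the polynomial $\chi$ has no positive root if $F_0<\sqrt{\mathcal D}$, where $\mathcal D=\frac{8m}\alpha(d-q^2)(1-a)$.

*Choice of $q_1$ in Case C.*

- If $\ell>2$, take $q_1=-1$.
- If $\ell\le2$, and either $d\ge3$ or $\ell<16/9$, take $q_1=0$. Then $F_0^2=(d+1)^2<8md/\ell=\mathcal D$.
- If $d=2$ and $16/9\le\ell\le2$, take $q_1=-1/3$. Then
$$\ell^2F_0^2=\frac{(7\ell-1)^2}9\le\frac{169}9<8\cdot\frac{17}9\cdot\frac{15}9\le\ell^2\mathcal D.$$

*Choice of $q_1$ in Case I.* If $\ell<dm$, take $q_1=-1$. If $\ell\ge dm$, take $q_1=-m/\sqrt\ell$, and write $u=m/d$ and $\Sigma=(\ell+1)/\sqrt\ell$. Then $a=u^2$, $q_1^2\le u$ and $\Sigma^2\ge d^2-d+2$. Using $d=1/(1-u)$, we find
$$F_0=2-3u+u^2+2u(d+1-\Sigma),\qquad \mathcal D\ge8u(1+u^3).$$
For $d=2$ this gives $F_0\le7/4$ and $\mathcal D\ge9/2$. For $d\ge3$, the bound $\Sigma\ge d-\frac12$ gives $F_0\le2+u^2$. The inequality $(2+u^2)^2<8u(1+u^3)$ is equivalent to $4(1-u)^2<7u^4$, which holds for $2/3\le u<1$. This proves (a).

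*Proof of (b).* In every case with $q_1<0$ we have $\alpha(1-a)>1$ on $[q_1,0]$. Since $q^2\le1$,
$$\mu_+^2\ge2\mu_+\mu_-=\frac\alpha m(d-q^2)(1-a)>1.$$
In Case I, $2\mu_-^2\le\mu_+\mu_-\le d^2/(2m)$, so $\mu_-<d$.

In Case C, $q_1<0$ forces $\ell\ge16/9$, so $(d+1)\ell>5$. Hence
$$F_0=d+1+2q+\frac{(d+1)q^2+2q}\ell\ \ge\ d+\frac45-2|q|\ \ge\ \frac45(d-q^2).$$
The last step uses $d\ge2$ and $(1-|q|)(3-2|q|)\ge0$. It follows that
$$\frac3{2\mu_-}\ge\frac1{\mu_-}+\frac1{\mu_+}=\frac{F_0}{(d-q^2)(1-a)}\ge\frac45,$$
so $\mu_-\le15/8<d$. ∎

**Proposition 4.** In both cases, and for all $d\ge2$ and $\ell>0$, no nonempty interval $(q',q_c)$ consists entirely of regular parameters.

*Proof.* The main step is the following.

**Claim.** If $q_0\in[q_1,q_c)$ and every $q\in(q_0,q_c)$ is regular, then $\eta_1$ extends to an analytic function of $(s,q)$ near $(1,q_0)$ that vanishes for $s=1$.

On $[q_0,q_c)$ the roots of $\chi$ are real and have positive product. They are positive for $q\ge0$, hence throughout. So $(1,0)$ is a stable node at $q_0$. Since overshooting is open, $\eta_1(1^-;q_0)=0$.

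Fix $s_*<1$ close to $1$. Let $z(q)\ne0$ be the point $(s_*,\eta_1(s_*;q))$ in the coordinates of (F3). It is analytic in $q$ near $q_0$. As $\Phi$ is a nonconstant rational function, $k(q)$ is not an integer for $q>q_0$ close to $q_0$.

*Suppose the normal form is linear,* with matrix $J(q)$. When $k$ is not an integer, the only orbits that lie on a regular analytic curve through the origin are those on eigenlines. Thus $\det\big(z(q),J(q)z(q)\big)=0$ for $q>q_0$ close to $q_0$. By analyticity this holds for all $q$ near $q_0$. The lines $\mathbb Rz(q)$ form an analytic family of invariant curves.

*Suppose $k(q_0)=N\ge2$ is an integer.* For $q>q_0$ close to $q_0$, the orbits lie on $z_1=0$ or on the curves $z_2=\frac{\mathcal R}{N-k}z_1^N+C|z_1|^k$. Regularity forces $z_1=0$ or $C=0$. By analyticity in $q$, one of the identities
$$z_1(q)\equiv0,\qquad\qquad \big(N-k(q)\big)z_2(q)\equiv\mathcal R(q)\,z_1(q)^N$$
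holds near $q_0$. In the first case we use the invariant curves $z_1=0$.

In the second case we show that $z_1(q_0)\ne0$. Otherwise $z_2(q_0)\ne0$, and $k-N$ vanishes to order at least $2$ at $q_0$. Then $\Phi'(q_0)=0$, so $q_0<0$. Lemma 3(b) provides $\mu\in[1,d]\cap(\mu_-,\mu_+)$. Since $q_0^2\le1$, Lemma 1 gives $\eta_1\le\mu(1-s)$. But $z_1=0$ is the curve $\eta\sim\mu_+(1-s)$, a contradiction. Thus $z_2=\big(z_2(q)/z_1(q)^N\big)z_1^N$ is an analytic family of invariant curves.

In every case we have an analytic family of invariant curves that contain the incoming orbit and pass through the node. No eigenline is vertical in the $(s,\eta)$-plane, so these curves are graphs over $s$. This proves the Claim.

Now suppose the proposition fails. The Claim propagates regularity down to $q_1$ and also applies at $q_1$. In particular $\chi$ has positive roots there, so $q_1=-1$ by Lemma 3(a). Moreover
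$$\omega=\partial_q\eta_1\big|_{q=-1}$$
is analytic at $s=1$. We compute $\omega$ and obtain a contradiction.

At $q=-1$ we have $a=1/\Lambda<1$ and $\beta=da\alpha$. Using $\ell+1=\alpha+\beta-m$, we find $\chi(1)=0$. By (3.1) with $\mu=1$, $B\equiv0$. Therefore
$$\eta_1(s;-1)=1-s.$$
Differentiating (3.1) at $\mu=1$, $q=-1$ gives
$$\partial_qB=2ms\Big[a(1+as)+\frac{1+a}\alpha\Big].$$
The linearization of $\mathcal N$ at the solution $1-s$ is $-(1-s)A\,\partial_s+(1-s)H-G/(1-s)$. Hence
$$\frac2\alpha s(1-s)(1+as)\,\omega'+\Big[1-a^2s^2-\frac{2a}\alpha s(1-s)\Big]\omega=2s(1-s)\Big[a(1+as)+\frac{1+a}\alpha\Big].$$
The substitution $\omega=(1+as)\varphi-(1-s)$ reduces this to
$$\frac2\alpha s(1-s)\,\varphi'+(1-as)\,\varphi=1-s.$$
The Taylor coefficients of $\varphi$ at $0$ satisfy
$$\varphi_0=1,\qquad \varphi_1=\frac{\alpha(a-1)}{\alpha+2}\ne0,\qquad \varphi_j=\frac{2j-2+\alpha a}{2j+\alpha}\,\varphi_{j-1}\quad(j\ge2).$$
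So the radius of convergence is exactly $1$. The only singular point of this linear equation on the unit circle is $s=1$. Thus $\varphi$, and hence $\omega$, is not analytic at $1$. This is the desired contradiction. ∎

## 5. The winding argument

For $q<q_c$ close to $q_c$, let $e^b>1$ be the next zero of $G$ after $1$. Explicitly, $q=q_ce^{-b/4}$ if $\Lambda<d$, and $q=q_ce^{-b/2}$ if $\Lambda\ge d$. The equilibrium $(e^b,0)$ is a saddle.

**Proposition 5.** Assume that $\eta_1$ is slow at $q_c$. For small $b>0$, one unstable separatrix of this saddle is a graph $\eta_S<0$ over $(1,e^b)$ and ends at $(1,0)$.

Fix a sign $\pm$ and a left neighbourhood of $q_c$. This neighbourhood contains at least $(\frac12-o(1))K$ regular parameters with $k\le K$ for which the analytic continuation of $\eta_1$ satisfies $\pm(\eta_1-\eta_S)>0$ just to the right of $s=1$.

*Proof.* **Step 1: complex time.** We allow $b$ to be complex. Put $\zeta=b-\log s$ and $\nu=b^n$, where $n=2$ if $\Lambda=d$ and $n=1$ otherwise. If $\Lambda=d$, the zeros of $G$ are $1,e^b,e^{2b}$. So in all cases
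$$G=\zeta(\zeta^n-\nu)\,U(\zeta,b),$$
with $U$ holomorphic near $(0,0)$ and $U(0,0)>0$. The saddle is at $\zeta=0$ and the node at $\zeta=b$.

Write $\eta=\eta_0\phi$ with $\eta_0=G/F$, and define $T$ by $d\zeta/dT=-\frac1n\zeta(\zeta^n-\nu)$. Then (2.5) becomes
$$\frac{d\phi}{dT}=c\left(\frac1\phi-1+p\,\phi\right),\qquad c=\frac{sF^2}{nAU},\qquad p=\frac{H\eta_0-A\,\partial_s\eta_0}F.\tag{5.1}$$
The functions $c,p$ are holomorphic in $(\zeta,b)$ near $(0,0)$ and real for real arguments. We have $c_0:=c(0,0)>0$ and $p(0,0)=0$. By (2.6),
$$k\sim c_0/\nu\qquad(\nu\downarrow0).\tag{5.2}$$

Let $\phi_1=\eta_1/\eta_0$. At $b=0$, in the real time for which $\dot s=A\eta$, we have $\dot\phi_1=F\,[1-(1-p\phi_1)\phi_1]$. Slowness gives $p\phi_1=O\big(\eta_1/(1-s)\big)\to0$. Hence $\phi_1\to1$ as $\zeta\downarrow0$.

Fix $\delta\in(0,\frac1{10})$. Choose $R$ large, and then restrict to $|b|$ small, so that
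$$|c/c_0-1|\le\delta,\quad |p|\le\delta/10\quad\text{for }|\zeta|\le R^{-1/n},\qquad\quad |\phi_1-1|<\delta\quad\text{at }\zeta=R^{-1/n}.$$
Normalize $T=0$ at $\zeta=R^{-1/n}$. The variable $\xi=\zeta^{-n}$ satisfies $d\xi/dT=1-\nu\xi$, so
$$1-\nu\xi=(1-\nu R)\,e^{-\nu T}.\tag{5.3}$$

*Invariance.* Consider a straight path in the $T$-plane with direction $e^{i\vartheta}$, $|\vartheta|\le\pi/3$, on which $|\xi|\ge R$. Along it the disc $\mathbb D=\{|\phi-1|\le\delta\}$ is forward invariant. Indeed, on $\partial\mathbb D$ the derivative of $\frac12|\phi-1|^2$ along the path is at most
$$-\delta^2\operatorname{Re}\big(e^{i\vartheta}c/\phi\big)+\delta\,|cp\phi|\le|c|\,\delta^2\left(-\frac{\cos(\pi/3+0.21)}{1.1}+0.11\right)<0.$$
So solutions starting in $\mathbb D$ continue along the whole path and stay in $\mathbb D$.

**Step 2: a bounded holomorphic function.** Let $T_0=12Re^{-i\pi/3}$. On the segment $[0,T_0]$ we have $d\xi/dT=1+O(\nu)$, so $\operatorname{Re}\xi\ge R$. Thus $\phi_1(T_0)\in\mathbb D$ is defined and holomorphic in $b$.

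Now let $\nu$ be small with $\operatorname{Re}\nu>0$, and let $b=\nu^{1/n}$ be the principal root. In the variable $\zeta$, equation (5.1) reads
$$\zeta\,\partial_\zeta\phi=\frac{nc}{\nu-\zeta^n}\left(\frac1\phi-1+p\phi\right).$$
The equation $\phi=1+p(0,b)\phi^2$ has a unique root $\phi_*$ in the interior of $\mathbb D$. The exponent in (F1) is $-nc(\phi_*^{-2}-p)/\nu$, which is not a positive real number. We obtain a holomorphic solution $\phi_S(\zeta)$ near $\zeta=0$, depending holomorphically on $\nu$.

Consider the ray
$$T=T_0-e^{i\vartheta}u,\qquad u\ge0,\qquad \vartheta=-\tfrac12\arg\nu\in\left(-\tfrac\pi4,\tfrac\pi4\right).$$
We check that $|\xi|\ge R$ on it. For $u\le24R$, this follows from $\xi=R+T+O(\nu)$ and $|T|\ge12R\sin(\pi/12)>3R$. For $u\ge24R$, (5.3) gives
$$|1-\nu\xi|\ge\exp\big(|\nu|(u/\sqrt2-14R)\big)\ge1+2R|\nu|.$$
This also shows that $\zeta\to0$ as $u\to\infty$. Here $\zeta=\xi^{-1/n}$ is continued from $T=0$ along the segment and the ray.

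By invariance, $\phi_S$ continues along the ray from $u=\infty$ to $T_0$, with values in $\mathbb D$. The path depends continuously on $\nu$, so locally in $\nu$ it can be replaced by a fixed compact segment. Hence $\phi_S(T_0)$ is holomorphic in $\nu$. With $\kappa=1/\nu$, the function
$$D(\kappa)=\phi_1(T_0)-\phi_S(T_0)$$
is therefore holomorphic and bounded on a half-plane $\operatorname{Re}\kappa>\kappa_0$.

**Step 3: a half turn around the node.** Let $\nu>0$ be real. On the sector $|\arg T|\le\pi/3$, (5.3) gives $\operatorname{Re}\xi\ge R$. Continuing along rays from $0$, we see that $\phi_1$ is holomorphic on this sector, with values in $\mathbb D$.

On the strip $-\pi/\nu\le\operatorname{Im}T\le\operatorname{Im}T_0$, the argument of $1-\nu\xi$ lies in $[6\sqrt3R\nu,\pi]$. Hence $\nu|\xi|\ge\sin(6\sqrt3R\nu)\ge R\nu$ there. Continuing along horizontal lines from $\operatorname{Re}T=-\infty$, we see that $\phi_S$ is holomorphic on the strip, with values in $\mathbb D$. On both domains $\xi$ avoids the negative axis, and $\zeta$ is the principal branch of $\xi^{-1/n}$.

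The line $\operatorname{Im}T=-\pi/\nu$ parametrizes the real interval $0<\zeta<b$, where $\eta_0<0$. On it $\phi_S$ is real, and $\eta_S=\eta_0\phi_S$ is the asserted separatrix.

Let $T_*$ be the point of this line with $\arg T_*=-\pi/3$, and put
$$E(\kappa)=\phi_1(T_*)-\phi_S(T_*).$$

*If $E$ is real, then $q$ is regular.* Indeed, $\phi_1(T_*)$ is then real. So $\phi_1$ is real on both horizontal edges of the half-strip
$$\operatorname{Re}T\ge\operatorname{Re}T_*,\qquad -\pi/\nu\le\operatorname{Im}T\le0.$$
The map $T\mapsto e^{-\nu T}$ sends this half-strip onto a half-disc with its centre removed. By (5.3), $e^{-\nu T}$ is a local analytic coordinate at the node. By Schwarz reflection and removal of a bounded singularity, $\phi_1$ is analytic at the node. Hence so is $\eta_1=\eta_0\phi_1$. For $s>1$, the difference $\eta_1-\eta_S$ has the sign of $-E$.

The segment $[T_0,T_*]$ lies in both domains. Subtracting the two equations (5.1) along it gives
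$$E=D\,e^{I},\qquad I=-\int_{T_0}^{T_*}c\left(\frac1{\phi_1\phi_S}-p\right)dT.$$
The function $I$ is continuous in $\kappa$, and
$$\operatorname{Im}I=\pi c_0\kappa\,\big(1+O(\delta)\big)+O(R),\tag{5.4}$$
with an absolute constant in $O(\delta)$.

**Step 4: counting.** If $D\equiv0$, then $E\equiv0$, and every $q<q_c$ near $q_c$ is regular. This contradicts Proposition 4. So one of the bounded holomorphic functions $D(\kappa)\pm\overline{D(\bar\kappa)}$ is not identically zero.

By (F4), its zeros cut $[\kappa_0+1,M]$ into $o(M)$ open intervals. On each of them, $D$ stays in an open half-plane bounded by a coordinate axis, so $\arg D$ varies by at most $\pi$.

Suppose $\operatorname{Im}I$ has increment $\Theta$ over such an interval. Since $\arg E=\arg D+\operatorname{Im}I$, the function $E$ meets each of the two open real half-axes at least $\Theta/(2\pi)-2$ times there. Summing over the intervals and using (5.4), we obtain at least
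$$\tfrac12c_0M\big(1-O(\delta)\big)-o(M)$$
regular parameters of each sign. Now use (5.2) and the fact that $\delta$ is arbitrary. ∎

## 6. From orbits to profiles

Let $q>0$, so that $1<r\le r_+$ and $\ell\epsilon<m$. Let $\Gamma$ be the orbit of $V$ given by $\eta_1$, and let $\Omega=\{1-\sigma<w<1\}$. In $\Omega$ we have $\Delta<0$.

### The inner end

*Case C.* Here $w$ is analytic in $s$, equals $1$ at $s=0$, and $\sigma^2=asw^2/\ell$. So $v=1-w$ is analytic in $\sigma^2$. The linearized equations at the saddle $P_1$ are
$$\dot v=-\epsilon v+(d-\ell\epsilon)\sigma^2,\qquad (\sigma^2)^{\cdot}=\frac{2\epsilon}\ell\sigma^2.$$
Hence $v\sim\frac{\ell(d-\ell\epsilon)}{(\ell+2)\epsilon}\sigma^2$, and $\Gamma$ starts in $\Omega$. Moreover $dx/d(\sigma^2)=-\Delta/(2\sigma\Delta_2)$ is analytic in $\sigma^2$ and equals $\ell/(2\epsilon)$ at $0$. So $\Gamma$ starts at some $Z_1>0$, where $w$ and $\sigma^2$ are analytic and $\partial_Z\sigma^2>0$.

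*Case I.* Here $w=\ell\epsilon/d\in(0,1)$ at $s=0$, and $\sigma^{-2}=\ell as/w^2$. So $\Gamma$ starts in $\Omega$, and $w$ is analytic in $\sigma^{-2}$. By (2.1), $d\log\sigma/dx$ is analytic in $\sigma^{-2}$ and equals $-1$ at $0$. Thus $Z^2$ is $\sigma^{-2}$ times a positive analytic function of $\sigma^{-2}$. Hence $w$ and $Z\sigma>0$ are analytic in $Z^2$ at $0$.

In both cases $\Gamma$ stays in $\{w<1\}$, because $\Delta_1=-(d-\ell\epsilon)\sigma^2<0$ on $w=1$. By (2.2), it cannot leave $\Omega$ at a point of $L$ where $\Pi>0$. Hence it stays in $\Omega$ while $s<\min(1,a^{-2})$. In particular $w>0$ on this part, so the changes of variables of §2 are valid there.

### The sonic crossing

Suppose $\Gamma$ ends at $P_2$ or $P_3$ along a regular analytic invariant curve that is transversal to $L$ and has nonzero eigenvalue. On this curve both $V$ and $\Delta$ have simple zeros. So $x$ is an analytic local parameter, and the solution of (1.1) continues analytically onto the other half of the curve.

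Transversality is automatic if $P_2\ne P_3$. Indeed, by (2.2) the Jacobian then maps the tangent of $L$ to a nonzero multiple of $(\ell,1)$, so this tangent is not an eigenvector.

### The outer end

**Lemma 6.** Let $P=(w_0,\sigma_0)$ be $P_2$. If $\ell\ge d$ and $r<r^*$ is close to $r^*$, we also allow $P=P_5$. Then every solution of (1.1) that enters
$$\mathcal Q(P)=\{w<w_0,\ 0<\sigma<\sigma_0\}$$
stays there for all larger $x$, and $Z^r(w,\sigma)\to(w_\infty,\sigma_\infty)$ with $\sigma_\infty>0$.

*Proof.* Since $\Delta_1(P)=0$ and $0<w_0<1$, we have $dw_0>\ell\epsilon$. So $\partial_\sigma\Delta_1(P)<0$.

We claim that also $\partial_w\Delta_2(P)<0$. By (2.1), $-\partial_w\Delta_2$ has the sign of $m(2v-\sigma_2-\sigma_3)+2\ell v$, where $v=1-w$. This is positive at $P_2$. If $\ell\ge d$ and $r=r^*$, then $P_5=P_3$, $\sigma_3=\sqrt d/(\ell+\sqrt d)$ and $m\sigma_2=\sqrt d-1<2\ell\sigma_3$. The claim at $P_5$ follows by continuity.

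The function $\Delta_2/\sigma$ is convex in $w$ and decreasing in $\sigma$. So it is positive on $\overline{\mathcal Q}\setminus\{P\}$. Since $w_0+\sigma_0\le1$, so is $\Delta$. Thus $\sigma$ decreases in $\mathcal Q$.

On the side $w=w_0$ we have $\Delta_1>0$, so $w'<0$. For very negative $w$ we have $w'>0$. The solution therefore stays in $\mathcal Q$, within a compact subset of $\overline{\mathcal Q}\setminus\{P\}$, and $\sigma\to0$ exponentially in $x$.

Next, $w'=-\frac{r-w}{1-w}\,w+O(\sigma^2)$ shows that $w\to0$ exponentially. The asymptotics follow from $\sigma'/\sigma=-r+O(|w|+\sigma)$ and $w'=-rw+O(w^2+\sigma^2)$. ∎

**Proposition 7.** If $\eta_1$ is slow at $q_c$, there is a sequence $r_n\uparrow r_c$, satisfying (1.2), of exponents with analytic profiles. These are cavity profiles through $P_3$ in Case C, and implosion profiles through $P_2$ in Case I.

*Proof.* Let $q<q_c$ be close to $q_c$, and let $S$ be the separatrix of Proposition 5.

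We first show that $S\subset\{w+\sigma<1\}$. The rays meeting $S$ cross $L$ between $P_2$ and $P_3$. There $V$ points into $\{w+\sigma<1\}$, by (2.2). So it suffices to check the start of $S$.

If the saddle is $P_5$, then $r<r_c=r^*$ and the claim is clear. Otherwise the saddle lies on $L$. Let $J$ be its Jacobian, $\lambda<0$ its stable eigenvalue, and $\mathbf e$ the unit tangent of $L$ pointing to the node. By (2.2), $J\mathbf e=-c'(\ell,1)$ with $c'>0$. As $q\to q_c$ we have $c'\to0$, while $\lambda$ stays away from $0$. The unstable eigenvector $(J-\lambda)\mathbf e$ thus has direction close to $\mathbf e$, so it is the initial direction of $S$. It points into $\{w+\sigma<1\}$, as required.

Let $\mathcal T$ be the open curvilinear triangle bounded by $S$ and the segments from the origin to its endpoints. In $\mathcal T$ we have $\Delta>0$. Apply Proposition 5 with the sign $-$ in Case C and $+$ in Case I. For the resulting parameters, $\Gamma$ crosses $L$ analytically at the node and enters $\mathcal T$. From then on, increasing $x$ corresponds to the backward flow of $V$.

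Let $P$ be the endpoint of $S$ with the smaller value of $t$. This is $P_2$, except in Case C with $\ell\ge d$, where it is $P_5$. By Lemma 6, it suffices to show that the backward orbit enters $\mathcal Q(P)$.

On the two open straight sides of $\mathcal T$ we have $y<0$, so $t$ decreases under the backward flow. If the orbit leaves $\mathcal T$, it therefore does so through the open segment from the origin to $P$. This segment lies in $\mathcal Q(P)$.

Suppose the orbit never leaves $\mathcal T$. Since $g\ne0$ in $\mathcal T$, the function $y$ vanishes at most once along it. So $t$ is eventually monotone. The backward limit set is then a connected invariant subset of one ray, and hence, by (2.3), a single equilibrium. It is not the node, which is a sink. It is not the saddle, because the orbit is not $S$. So it is the origin, and again the orbit enters $\mathcal Q(P)$. ∎

Lemma 2 and Proposition 7 prove **Theorem B**, and also Theorem A(2) for $\ell\ge1$.

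## 7. The threshold, and the proof of Theorem A

We now work in Case C.

**Lemma 8.** There is $\ell_c\in(0,1)$ such that, at $q=q_c$, the solution $\eta_1$ overshoots for $\ell<\ell_c$, is strong for $\ell=\ell_c$, and is slow for $\ell>\ell_c$.

*Proof.* By Lemma 2 we may assume $\ell\le1$. Then $q_c=\sqrt\ell$ and $a=1$.

*Small $\ell$ overshoots.* For $0<s\le1$ and $\frac12\le\eta\le1$, we have, with $C=C(d)$,
$$A\eta'=\frac G\eta-F+H\eta\ \ge\ \frac d\eta+\eta-(d+1)-\frac{Cs}{\sqrt\ell}\ \ge\ -\frac{Cs}{\sqrt\ell}.$$
Since $A\ge2s/\ell$, it follows that $\eta_1\ge1-C\sqrt\ell$ on $[0,1]$ for small $\ell$.

*Slowness is open in $\ell$.* Suppose $\ell_0$ is slow, and fix $\mu\in(0,\mu_+)$. By (3.1) there is $s_*<1$ such that $B<0$ on $[s_*,1]$ and $\eta_1(s_*)<\mu(1-s_*)$. These inequalities and $\mu<\mu_+$ persist for $\ell$ near $\ell_0$. The comparison in Lemma 1 then gives $\eta_1\le\mu(1-s)$ on $[s_*,1)$, so $\ell$ is slow.

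*Monotonicity.* The function $\psi_\ell=\eta_1/\sqrt\ell$ satisfies $\psi_\ell(0)=\ell^{-1/2}$ and $2ms(1+s)\psi\psi'=\mathcal M(s,\psi,\ell)$, where
$$\mathcal M=(d-\ell s)(1-s)^2-\big[\sqrt\ell\,(d+1)(1+s)^2+4(\ell+1)s\big]\psi+\big(\ell+(d-2)s\big)\psi^2.$$
The bound $w<1$ from §6 reads $\psi_\ell<(1+s)/\sqrt\ell+2s$. For positive $\psi$ satisfying this bound,
$$\partial_\ell\mathcal M=-s(1-s)^2-\psi\left[\frac{(d+1)(1+s)^2}{2\sqrt\ell}+4s-\psi\right]<0.$$
Let $\ell_1<\ell_2$. At a first contact of $\psi_{\ell_1}$ and $\psi_{\ell_2}$, their common value satisfies the bound for every $\ell\in[\ell_1,\ell_2]$. So $\psi_{\ell_1}'>\psi_{\ell_2}'$ there, which is impossible. Thus $\psi_{\ell_1}>\psi_{\ell_2}$ on $[0,1)$.

It follows that the overshooting values form an interval $(0,\ell')$ and the slow values an interval $(\ell'',1]$, with $0<\ell'\le\ell''<1$. All values in $[\ell',\ell'']$ are strong. For these,
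$$\psi_\ell\sim\frac{\sqrt\ell\,(d+1)+\ell+1}m\,(1-s)\qquad(s\uparrow1).$$
The coefficient increases strictly with $\ell$, whereas $\psi_\ell$ decreases with $\ell$. Hence $\ell'=\ell''$. ∎

**Proof of Theorem A(2).** Combine Lemma 8 and Proposition 7. ∎

**Proof of Theorem A(1).** It remains to treat $\ell\le\ell_c$. We use (2.5) with $q\in[\sqrt\ell,1]$. Now $a\ge1$, the point $(1,0)$ is $P_2$, and $P_3$ is at $s=a^{-2}$. For $q>\sqrt\ell$, $P_2$ is a saddle and $P_3$ is a sink.

We claim that for some such $q$, the function $\eta_1$ is positive on $[0,1)$ and $\Gamma$ reaches $P_2$ along the analytic curve of (F2). If $\ell=\ell_c$, take $q=\sqrt\ell$.

If $\ell<\ell_c$, let $O$ be the set of $q\in[\sqrt\ell,1]$ for which $\eta_1$ is positive on all of $[0,1]$. It is relatively open and contains $\sqrt\ell$. At $q=1$ we have $\chi(1)=-4(1+1/\ell)<0$, so Lemma 1 with $\mu=1$ shows that $1\notin O$.

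Take the smallest $q\notin O$. For this $q$, $\eta_1$ first tends to zero at some $s_0\in[a^{-2},1]$. If $s_0<1$, then $\Gamma$ either converges to the sink $P_3$ or crosses $\eta=0$ transversally. Both behaviours persist for slightly smaller $q$, contradicting minimality. So $s_0=1$, and the claim holds.

The orbit $\Gamma$ stays in $\Omega$. For $s<a^{-2}$ this was shown in §6. For $a^{-2}\le s<1$ we have $\ell^2\sigma^2/w^2=q^2s<1$. So by (2.4), $y\le0$ on the corresponding part of $L$, whereas $y>0$ on $\Gamma$.

At $P_2$ both off-diagonal entries of the Jacobian of $V$ are negative, by the proof of Lemma 6. The eigenvector of the smaller eigenvalue therefore has two nonzero components of the same sign. So the invariant curve is transversal to $L$, and its other half enters $\mathcal Q(P_2)$. By §6 it defines an analytic cavity profile. ∎

**Proof of Theorem A(3).** A cavity profile must leave the saddle $P_1$ along its unstable manifold $\Gamma$. It follows $\Gamma$ inside $\Omega$ until it first meets $L$, and that point must be an equilibrium. For $r$ slightly larger than $r_+$ there is no such point, since $\Pi>0$.

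At $r=r_+$ we have $q=q_c=\sqrt\ell<1$, and $\eta_1$ overshoots. Choose $s_*>1$ such that $\eta_1>0$ on $[0,s_*]$ and $q_c^2s_*<1$. For $q\le q_c$ close to $q_c$ these inequalities persist, and also $a^{-2}<s_*$.

To reach $P_2$ or $P_3$, the profile would thus have to pass the ray $s=s_*$ and then recross it inside $\Omega$. By (2.4), $y>0$ where this ray meets $L$. Hence $y>0$ on the whole part of the ray that lies in $\Omega$. So $\dot s>0$ there, and recrossing is impossible. ∎

## References

1. V. I. Arnold, *Geometrical Methods in the Theory of Ordinary Differential Equations*, 2nd ed., Springer, 1988.
2. N. N. Brushlinskaya, A finiteness theorem for families of vector fields in the neighborhood of a singular point of Poincaré type, *Funct. Anal. Appl.* 5 (1971).
3. K. V. Brushlinskii and Ya. M. Kazhdan, On auto-models in the solution of certain problems of gas dynamics, *Russian Math. Surveys* 18 (1963).
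4. T. Buckmaster, G. Cao-Labora and J. Gómez-Serrano, Smooth imploding solutions for 3D compressible fluids, *Forum Math. Pi* 13 (2025).
5. J. Chen, S. Shkoller and V. Vicol, Smooth and stable Euler implosions, arXiv:2605.00808.
6. S. Cicortas, I. Rodnianski and E. Sandine, Instability of self-similar implosions for the compressible Euler equations, arXiv:2611.07762.
7. F. Dumortier, J. Llibre and J. C. Artés, *Qualitative Theory of Planar Differential Systems*, Springer, 2006.
8. C. Hunter, On the collapse of an empty cavity in water, *J. Fluid Mech.* 8 (1960).
9. J. Jang, J. Liu and M. Schrecker, On self-similar converging shock waves, *Arch. Ration. Mech. Anal.* 249 (2025), article 24.
10. H. K. Jenssen and C. Tsikkou, Non-isentropic cavity flow for the multi-d compressible Euler system, *Nonlinearity* 39 (2026); arXiv:2509.16435.
11. J. Kim, On smooth holosphere solutions to compressible Euler equation, arXiv:2608.30443. Also listed as *On smooth self similar solution to compressible Euler equation with physical vacuum*.
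12. K. U. Kristiansen and P. Szmolyan, Analytic weak-stable manifolds in unfoldings of saddle-nodes, arXiv:2403.01488.
13. R. B. Lazarus, Self-similar solutions for converging shocks and collapsing cavities, *SIAM J. Numer. Anal.* 18 (1981), 316–371.
14. F. Merle, P. Raphaël, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid I: Smooth self-similar inviscid profiles, *Ann. of Math.* 196 (2022).
15. C. Rousseau and L. Teyssier, Analytical moduli for unfoldings of saddle-node vector fields, *Moscow Math. J.* 8 (2008).
16. F. Shao, S. Wang, D. Wei and Z. Zhang, Blow-up of the 3-D compressible Navier–Stokes equations for monatomic gases, arXiv:2501.15701.
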